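# Beilinson's formula for the K-theory of a field, and general linear groups modulo conjugation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Beilinson conjectured that the rational K-groups of a field are Ext groups of mixed Tate motives. For every field satisfying Beilinson–Soulé vanishing, which is needed to define that category, we prove that his comparison map is surjective in all degrees and weights. We also prove that it is bijective in weights at most 5, in degrees at most 2, and in the top three degrees of every weight. These results follow from an unconditional theorem on the K(π,1) conjecture of Bloch and Kříž. Over an algebraically closed field, we identify their bar construction with the space underlying Inassaridze's equivariant homology of the general linear group. We disprove Inassaridze's conjecture on $K_3$, prove it $p$-locally for unital rings of characteristic $p$, and show that $p$-local K-theory in characteristic $p$ is a simplicial commutative ring.

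## 1. Introduction

For a group $G$ with operators $\Gamma$, Inassaridze [In] defined groups $H^\Gamma_*(G)$. By his equivariant bar resolution, they are the homology of the strict quotient $BG/\Gamma$ of the nerve of $G$. He asked how the higher K-groups of a ring $A$ are related to the equivariant homology of $GL(A)$ under conjugation. In particular, he conjectured that $K_3(A)\cong H_3^{St(\mathbb Z)}(St(A))$.

The basic case is $GL(F)$ acting on itself, for an algebraically closed field $F$. We show that the rational answer is then the bar construction of Bloch and Kříž. The shape of that bar construction is predicted by the K(π,1) conjecture, which is the subject of our main theorem.

### 1.1. The K(π,1) conjecture

Let $F$ be any field and let $\mathcal N(F)=\bigoplus_{n\ge0}R\Gamma(F,\mathbb Q(n))$ be its motivic cochain algebra, graded by the weight $n$. Let $\Lambda V$ be its minimal model, with generators $V^j(n)$ in degree $j$ and weight $n$. The K(π,1) conjecture [BK] says that $V^j=0$ for $j\neq1$. It has two halves.

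The vanishing for $j\le0$ is equivalent to the Beilinson–Soulé conjecture:

$$H^j(F,\mathbb Q(n))=0\quad\text{for } j\le0<n.\tag{BS}$$

If (BS) holds, the abelian category $MT(F)$ of mixed Tate motives exists [Le1]. It consists of the finite-dimensional graded comodules over the Lie coalgebra $\mathcal L=V^1$ [KM, Part IV], [Le2]. The inclusion $\Lambda\mathcal L\subset\Lambda V$ induces

$$\beta_{j,n}\colon \operatorname{Ext}^j_{MT(F)}(\mathbb Q,\mathbb Q(n))=H^j(\Lambda\mathcal L)(n)\longrightarrow H^j(F,\mathbb Q(n))=K^{(n)}_{2n-j}(F)_{\mathbb Q}.$$

The vanishing for $j\geq2$ is the silly filtration conjecture [Po]. Given (BS), it is equivalent to Beilinson's conjecture [Be, §5.10] that every $\beta_{j,n}$ is bijective.

**Previous results.** For formal reasons, $\beta_{j,n}$ is bijective for $j\le1$ and injective for $j=2$. The conjecture holds for finite and global fields, which have no rational motivic cohomology in degrees $\ge2$.

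For general fields, the known results lie on or next to the diagonal, or in weight at most 3. They use explicit polylogarithmic models for $\mathcal L$, and treat:

- $j=n$, by Nesterenko–Suslin [NS] and Totaro [To];
- $(j,n)=(1,2)$, by Bloch and Suslin [Su];
- $j=n-1$, by Bolbachan [Bol];
- $n=3$, by Kupers, Rudenko and Sierra [KRS1].

The last authors introduced the *Goncharov Lie coalgebra* $\mathcal G$ of $F$ and presented it by polylogarithmic symbols. They conjecture that $H^j(\Lambda\mathcal G)(n)\cong K^{(n)}_{2n-j}(F)_{\mathbb Q}$ [KRS1, Conjecture A.b], and prove this for number fields [KRS2].

**Theorem A.** *Let $F$ be any field.*

1. *There is a cell algebra $\mathcal B$, all of whose generators have degree $\le1$, and a morphism $\mathcal B\to\mathcal N(F)$ that is surjective on cohomology in every degree and weight.*
2. *$V^j(n)=0$ whenever $j\ge2$ and $n\le 2j+1$.*

In particular, in weights $n\le5$ the K(π,1) conjecture is equivalent to (BS).

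**Corollary B.** *Suppose that $F$ satisfies (BS).*

1. *The map $\beta_{j,n}$ is surjective for all $j$ and $n$. More precisely, there is a morphism of Lie coalgebras $\mathcal G\to\mathcal L$ such that every composite $H^j(\Lambda\mathcal G)(n)\to K^{(n)}_{2n-j}(F)_{\mathbb Q}$ is surjective.*
2. *The map $\beta_{j,n}$ is bijective if $j\le2$ or $j\ge n-2$. In particular, it is bijective for all $j$ if $n\le5$.*

We do not prove the whole K(π,1) conjecture. We say nothing about (BS), and injectivity of $\beta_{j,n}$ remains open for $3\le j\le n-3$. The first open case is $(j,n)=(3,6)$.

### 1.2. General linear groups modulo conjugation

Let $k$ be a field and $A$ a nonzero unital associative $k$-algebra. Put $X_k(A)=BGL(A)/GL(k)$, the strict quotient by conjugation. Its homology is $H_*^{GL(k)}(GL(A))$.

**Theorem C.** *The space $X_k(A)$ is weakly equivalent to a simplicial abelian group, so its homotopy groups determine its homology. For $m\geq1$:*

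1. *If $k$ is algebraically closed, then $\pi_mX_k(A)\cong\pi_m\big(\tau_{\ge1}K(A)\otimes_{K(k)}H\mathbb Z\big)$.*
2. *If $k$ is finite of characteristic $p$, then $\pi_mX_k(A)\otimes\mathbb Z_{(p)}\cong K_m(A)\otimes\mathbb Z_{(p)}$.*

*In particular, for an algebraically closed field $F$,*

$$\pi_m\big(BGL(F)/GL(F)\big)_{\mathbb Q}\cong\bigoplus_{n\ge1}H^{2n-1-m}\big(\mathbb Q\otimes^L_{\mathcal N(F)}\mathbb Q\big)(n).\tag{1}$$

The cohomology of the bar construction on the right is $\Lambda(V[1])$. Thus the K(π,1) conjecture for such $F$ says that weight $n$ occurs in (1) only for $m=2n-1$. Theorem A shows that it does not occur for $m\le\min(2n-2,(3n+1)/2)$.

Theorem C(1) is an algebraic analogue of Lawson's theorem on deformation K-theory [La]. The proof of part (2) gives more.

**Theorem D.** *For a quasi-compact quasi-separated $\mathbb F_p$-scheme $S$, the connective $E_\infty$-ring $K(S)_{(p)}$ naturally comes from a simplicial commutative ring. Hence $K_*(S)_{(p)}$ has divided powers in positive even degrees. In particular, $y^p\in pK_{2mp}(S)$ for every $y\in K_{2m}(S)$ with $m\ge1$.*

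Finally, we settle Inassaridze's conjecture.

**Theorem E.**

1. *For $A=\mathbb Z$, and for the non-unital ring $A=\mathbb Z\times t\mathbb Z[t]$, the group $H_3^{St(\mathbb Z)}(St(A))$ has infinite rank, whereas $K_3(A)=\mathbb Z/48$.*
2. *For every unital $\mathbb F_p$-algebra $A$, we have $H_3^{St(\mathbb Z)}(St(A))\otimes\mathbb Z_{(p)}\cong K_3(A)\otimes\mathbb Z_{(p)}$.*

Sections 2–4 prove Theorem A and Corollary B. Sections 5–6 prove the remaining results.

## 2. Conventions and quoted results

Colimits and tensor products of spaces, spectra and dg algebras are derived.

In §§2–4, an *algebra* is a commutative dg $\mathbb Q$-algebra $\mathcal A=\bigoplus_{n\ge0}\mathcal A(n)$ with $\mathcal A(0)\simeq\mathbb Q$. Cohomological degrees are arbitrary integers. We identify these with weight-graded rational $E_\infty$-algebras. A *cell algebra* is one built by successively adjoining free generators.

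Adjoining generators weight by weight gives a minimal model $\Lambda V$ of $\mathcal A$, with $dV\subset\Lambda^{\ge2}V$. Here $V$ is the cohomology of the derived indecomposables $Q\mathcal A$. The functor $Q$ preserves colimits. We call the natural map $H^j(\mathcal A)(n)\to H^j(Q\mathcal A)(n)$ the *linear part*. We write

$$\mathcal A^\natural=\bigoplus_n\mathcal A(n)[2n],\qquad \pi_m\mathcal A^\natural=\bigoplus_nH^{2n-m}(\mathcal A)(n).$$

A *graded monoid* is an $E_\infty$-space $M=\coprod_{r\ge0}M_r$ over $\mathbb N$ with $M_0$ contractible. Let $K(M)$ be its group completion spectrum. Let $\mathbf R(M)$ be the algebra with

$$\mathbf R(M)(r)=C_*(M_r;\mathbb Q)[-2r].$$

Thus $H_d(M_r;\mathbb Q)$ has weight $r$ and degree $2r-d$, and $\mathbf R(M)^\natural=\mathbb Q[M]$.

For an affine scheme $X$, put $\mathcal M(X)=\coprod_rBGL_r(\mathcal O(X))$. Direct sum and tensor product make it an $E_\infty$-semiring. Group completion takes $E_\infty$-semirings to $E_\infty$-rings [GGN].

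Let $k_0$ be the prime field of $F$. For connected smooth $X$ over $k_0$, define $\mathcal N(X)$ as for fields. We use three known results.

**(Q1)** The Chern character is a natural equivalence of $E_\infty$-rings $K(X)_{\mathbb Q}\simeq\mathcal N(X)^\natural$, for such $X$ and for $X=\operatorname{Spec}F$ [CD, §§14.1, 14.2, 16.1]. On $K_m$ with $m>0$, the Chern class $c_n$ equals $(-1)^{n-1}(n-1)!\,ch_n$.

**(Q2)** By theorems of Quillen and Borel, $H^j(k_0,\mathbb Q(n))=0$ for $n\ge1$ and $j\ne1$; see [Qu1] and [DG, §1]. If $X$ is a finite product of groups $GL_r$ over $k_0$, then $H^*\mathcal N(X)$ is an exterior algebra over $H^*\mathcal N(k_0)$. Each factor $GL_r$ contributes one generator of weight $i$ and degree $2i-1$, for each $1\le i\le r$ [Bi].

**(Q3)** If $F$ is infinite, the rational $E_\infty$-homology of $\mathcal M(F)$ vanishes in rank $r$ and homological degree $d\le2r-2$, except for one copy of $\mathbb Q$ at $(r,d)=(1,0)$. This is due to Galatius, Kupers and Randal-Williams [GKRW, Theorems A and B].

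In our grading, (Q3) says that $\mathbf R=\mathbf R(\mathcal M(F))$ has a minimal model

$$\Lambda(\mathbb Q\sigma\oplus U),\qquad \sigma\text{ of weight 1 and degree 2},\qquad U\text{ in degrees}\le1.\tag{2}$$

The Goncharov Lie coalgebra is by definition $\mathcal G=U^1$, with cobracket given by the quadratic part of the differential [KRS1].

For finite $F$ we have $\mathcal N(F)\simeq\mathbb Q$, and there is nothing to prove. We therefore assume that $F$ is infinite in §§3–4.

## 3. Surjectivity

The idea is that the Chern polynomial is a morphism of algebras taking rank to weight. It can therefore be evaluated on the generators in (2).

For $z\in H_m(GL_r(F);\mathbb Q)$, let $c_n(z)\in H^{2n-m}(F,\mathbb Q(n))$ be the value on $z$ of the universal Chern class. Let $x$ be a variable of weight 1 and degree 2.

**Lemma 3.1.** *There is a morphism of algebras $c\colon\mathbf R\to\mathcal N(F)[x]$ that sends $z\in H_m(GL_r(F);\mathbb Q)$ to $\sum_{n=0}^rc_n(z)x^{r-n}$.*

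*Proof.* Work in the symmetric monoidal ∞-category $\mathcal D=\lim_N DM(\mathbb P^N_F;\mathbb Q)$, and put $T=\mathbb Q(1)[2]$. For a finite-dimensional $F$-vector space $W$, let $Th(W)\in\mathcal D$ be the Thom motive of $W\otimes\mathcal O(1)$. This defines a symmetric monoidal functor $(\mathcal M(F),\oplus)\to(\mathcal D,\otimes)$. The zero sections give a symmetric monoidal transformation $\mathbf 1\to Th$.

The Thom isomorphisms $Th(W)\simeq T^{\otimes\dim W}$ are natural and symmetric monoidal in the homotopy category. The space of automorphisms of $T^{\otimes r}$ is the discrete group $\mathbb Q^\times$. So the objects equivalent to powers of $T$, with their equivalences, form an ordinary groupoid, and the Thom isomorphisms are automatically coherent.

Composing, we obtain a map of $E_\infty$-spaces over $\mathbb N$,

$$\mathcal M(F)\longrightarrow\coprod_r\operatorname{Map}_{\mathcal D}(\mathbf 1,T^{\otimes r}),$$

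where the target has its multiplicative structure. Its adjoint is a morphism $\mathbf R\to\mathcal N(\mathbb P^\infty_F)\simeq\mathcal N(F)[x]$. In rank $r$, it is the Euler class of $W\otimes\mathcal O(1)$ over $BGL_r(F)\times\mathbb P^\infty_F$. That class is $\sum c_n(W)x^{r-n}$. ∎

By (Q1), applied to Hurewicz images of K-theory classes:

$$\text{every class in }H^*\mathcal N(F)\text{ is a coefficient of }c(z)\text{ for some }z\in H^*\mathbf R.\tag{3}$$

Represent $c$ by a strict morphism $\Lambda(\mathbb Q\sigma\oplus U)\to\Lambda V[x]$. Then $c(\sigma)=x$.

**Proof of Theorem A(1).** Choose a homogeneous basis of $U$. For each basis element $u$, of weight $w$, introduce symbols $u_a$ for $0\le a<w$. Give $u_a$ weight $w-a$ and degree $\deg u-2a$, which is at most 1. Let $\mathcal B$ be the free graded-commutative algebra on these symbols. Define a multiplicative map

$$\tilde c\colon\Lambda(\mathbb Q\sigma\oplus U)\to\mathcal B[x],\qquad\sigma\mapsto x,\quad u\mapsto\sum_{a<w}u_ax^a.$$

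The coefficient of $x^w$ in $\tilde c(du)$ vanishes. Indeed, $du=0$ if $w=1$. If $w\ge2$, the coefficient has weight 0 and degree $\deg u+1-2w<0$.

We may therefore define a derivation $d$ of $\mathcal B$ by

$$\sum_a(du_a)x^a=\tilde c(du).$$

Then $d\tilde c=\tilde cd$, and comparing coefficients gives $d^2=0$. Ordering the symbols $u_a$ by the weight of $u$ shows that $\mathcal B$ is a cell algebra.

The coefficient of $x^w$ in $c(u)$ also vanishes, since it has weight 0 and negative degree. Send $u_a$ to the coefficient of $x^a$ in $c(u)$. This defines a morphism $\mathcal B\to\Lambda V$ such that $c$ factors as

$$\Lambda(\mathbb Q\sigma\oplus U)\xrightarrow{\ \tilde c\ }\mathcal B[x]\longrightarrow\Lambda V[x].$$

If $z$ is a cocycle, the coefficients of $\tilde c(z)$ are cocycles of $\mathcal B$ lifting those of $c(z)$. Now apply (3). ∎

**Proof of Corollary B(1).** The ideal generated by $U^{\le0}$ is stable under $d$, because a decomposable monomial of degree $\le1$ has a factor of degree $\le0$. The quotient by this ideal is $\Lambda\mathcal G[\sigma]$; compare the Koszul truncation of [KRS2].

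Under (BS), $V$ lies in degrees $\ge1$. Every element of $\Lambda V[x]$ of positive weight and degree $\le1$ then belongs to $\mathcal L$. Hence $c$ kills $U^{\le0}$ and maps $\mathcal G$ to $\mathcal L$. It therefore factors through $\Lambda\mathcal G[\sigma]\to\Lambda\mathcal L[x]$, and (3) gives the result. ∎

## 4. The vanishing range

We first show that cohomology classes of degree $\ge2$ have zero linear part even after the generators of weight 1 are killed. Counting degrees then gives Theorem A(2).

Put $P=BF^\times$. It acts on the graded monoid $\mathcal M(F)$ by tensor product. The next lemma is a form of Rognes's rank filtration [Ro]. The action of $P$ is also used in [GKRW].

**Lemma 4.1.** *Let $n\ge2$. Let $M\to\mathcal M(F)$ be a $P$-equivariant map of graded monoids that is an equivalence in ranks $<n$. Then the map of homotopy orbits*

$$(K(M)_{\mathbb Q})_{hP}\longrightarrow(K(F)_{\mathbb Q})_{hP}$$

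*is surjective on $\pi_m$ for $m\le2n-2$.*

*Proof.* Let $\epsilon\colon\mathbb Q[M]\to\mathbb Q$ be the ungraded augmentation induced by $M\to *$. Write $Q_\epsilon$ for derived indecomposables with respect to it. There is a natural equivalence

$$Q_\epsilon\mathbb Q[M]\simeq K(M)_{\mathbb Q}.$$

Indeed, maps from either side to a rational spectrum $I$ are $E_\infty$-maps $M\to\Omega^\infty I$. For the left side, view $\Omega^\infty I$ as the monoid $1+I$ in the square-zero extension $\mathbb Q\oplus I$.

For an algebra $\mathcal A$, let $\mathcal A_{<n}$ be the subalgebra of its minimal model generated in weights $<n$. This is the coreflection of $\mathcal A$ onto cell algebras generated in weights $<n$. It is therefore functorial, and it inverts morphisms that are equivalences in those weights. We obtain a $P$-equivariant factorization

$$\mathbf R_{<n}\simeq\mathbf R(M)_{<n}\longrightarrow\mathbf R(M)\longrightarrow\mathbf R.$$

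Apply $(-)^\natural$, and augment each term through the last one. By (Q3), $\mathbf R^\natural$ is obtained from $\mathbf R_{<n}^\natural$ by adjoining generators of homological degree $\ge2n-1$. So the composite

$$Q_\epsilon(\mathbf R_{<n}^\natural)\longrightarrow K(M)_{\mathbb Q}\longrightarrow K(F)_{\mathbb Q}$$

has $(2n-2)$-connected cofibre. Taking homotopy orbits preserves this connectivity. ∎

Recall that $V(1)=F^\times_{\mathbb Q}$, in degree 1. Put

$$\overline{\mathcal N}=\mathcal N(F)\otimes_{\Lambda V(1)}\mathbb Q\simeq\Lambda V/(V(1)).$$

This is a minimal algebra with generators $V(n)$, $n\ge2$.

**Proposition 4.2.** *For $j,n\ge2$, the linear part $H^j(\overline{\mathcal N})(n)\to V^j(n)$ is zero.*

*Proof.* We approximate $F$ by general linear groups of rank less than $n$. The construction is suggested by the observation of Bhatt and Lurie that K-theory is left Kan extended from smooth algebras [EHKSY, Appendix A].

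*Step 1: the approximation.* Let $\mathcal T$ be the category of finite products of the $k_0$-schemes $GL_r$, $r<n$, with all $k_0$-morphisms. Let $\mathcal I$ be the opposite of the category of pairs $(X,y)$, where $X\in\mathcal T$ and $y\in X(F)$. It has finite coproducts, so it is sifted.

For a contravariant functor $\Phi$, put

$$\Phi^\flat=\operatorname*{colim}_{(X,y)\in\mathcal I}\Phi(X).$$

Evaluation at the points $y$ gives a map $\Phi^\flat\to\Phi(F)$. By Yoneda's lemma, this is an equivalence of spaces when $\Phi$ is represented by an object of $\mathcal T$.

Sifted colimits preserve algebraic structures. Thus $\mathcal M^\flat$ is an $E_\infty$-semiring over $\mathbb N$, and $\mathcal N^\flat$ is an algebra.

*Step 2: $Q\mathcal N^\flat(n)$ has no cohomology in degrees $\ge2$.* By (Q2), the bar construction of $\mathcal N(k_0)$ has cohomology only in degree 0. So $Q\mathcal N(k_0)$ is concentrated in degree 1.

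For $X\in\mathcal T$, (Q2) also shows that $\mathcal N(X)$ is the tensor product of $\mathcal N(k_0)$ with a free algebra on generators of weight $<n$. Hence $Q\mathcal N(X)(n)\simeq Q\mathcal N(k_0)(n)$. The claim follows because $Q$ preserves colimits.

*Step 3: lifting classes.* Since $BGL_r$ is the realization of $GL_r^{\bullet}$, the map $\mathcal M^\flat\to\mathcal M(F)$ is an equivalence in ranks $<n$. In particular, both have rank-one part $P$, which acts compatibly on them by multiplication. By (Q1) there are maps of $E_\infty$-rings

$$\mathbb Q[P]\to K(\mathcal M^\flat)_{\mathbb Q}\to(\mathcal N^\flat)^\natural\to\mathcal N(F)^\natural\simeq K(F)_{\mathbb Q}.$$

Homotopy orbits by $P$ are given by $-\otimes_{\mathbb Q[P]}\mathbb Q$. Lemma 4.1 therefore shows that

$$(\mathcal N^\flat)^\natural\otimes_{\mathbb Q[P]}\mathbb Q\longrightarrow\mathcal N(F)^\natural\otimes_{\mathbb Q[P]}\mathbb Q\tag{4}$$

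is surjective on $\pi_m$ for $m\le2n-2$.

The ring $\mathbb Q[P]$ is free on $F^\times_{\mathbb Q}$ in homological degree 1. A map out of it is thus determined up to homotopy by its effect on $\pi_1$. The class of $u\in F^\times$ in $\pi_1(\mathcal N^\flat)^\natural$ comes from the coordinate $t\in K_1(GL_1)$, at the object $(GL_1,u)$. It therefore has weight 1.

It follows that $\mathbb Q[P]\to(\mathcal N^\flat)^\natural$ is homotopic to the map induced by a weight-preserving morphism $\Lambda V(1)\to\mathcal N^\flat$. So (4) comes from a morphism of algebras

$$\overline{\mathcal N}{}^\flat:=\mathcal N^\flat\otimes_{\Lambda V(1)}\mathbb Q\longrightarrow\overline{\mathcal N}.$$

Taking $m=2n-j$, we see that this is surjective on $H^j(-)(n)$ for $j\ge2$.

Since $n\geq2$, we have $Q\overline{\mathcal N}{}^\flat(n)\simeq Q\mathcal N^\flat(n)$. By Step 2, every class in $H^j(\overline{\mathcal N}{}^\flat)(n)$ has zero linear part. By naturality, so does its image. ∎

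**Proof of Theorem A(2).** We show by induction on $n$ that $V^j(n)\ne0$ and $j\ge2$ imply $j+1\le n/2$. This is vacuous for $n=1$.

By the induction hypothesis, every generator of weight $w$, with $2\le w<n$, has degree at most $w/2$. Let $0\ne v\in V^j(n)$ with $j\ge2$. Proposition 4.2 shows that $v$ is not a cocycle in $\Lambda V/(V(1))$. So $dv$ contains a monomial of degree $j+1$ and weight $n$ whose factors have weights between 2 and $n-2$. Adding the degree bounds for these factors gives $j+1\le n/2$. ∎

**Proof of Corollary B(2).** The complex $Y=\Lambda V/\Lambda\mathcal L$ is spanned by monomials containing a generator of degree $i\ge2$. By Theorem A(2), the weight of such a generator exceeds its degree by at least $i+2\ge4$. For a generator of degree 1, the weight is at least the degree.

Hence $Y(n)$ is concentrated in degrees $2,\dots,n-4$. The kernel of $\beta_{j,n}$ is a quotient of $H^{j-1}(Y)(n)$, so it vanishes unless $3\le j\le n-3$. Surjectivity is part (1). ∎

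## 5. The conjugation quotient

We will use the following standard fact. If $Y$ is a connected simplicial commutative monoid, then its degreewise group completion $Y\to Y^{gp}$ is a weak equivalence. Indeed, $\mathbb Z[Y_q^{gp}]$ is a localization of $\mathbb Z[Y_q]$, so $BY_q\to BY_q^{gp}$ is a homology equivalence of connected H-spaces. Now realize in $q$ and take loops.

Let $k$ and $A$ be as in §1.2. Let $\mathcal C_q$ be the category of tuples $(W;g_1,\dots,g_q)$, where $W$ is a finite-dimensional $k$-vector space and $g_i\in\operatorname{Aut}_A(W\otimes_kA)$. Morphisms are $k$-linear maps $f$ such that $f\otimes1$ intertwines the $g_i$.

The formulas for the nerve make $\mathcal C_\bullet$ a simplicial $k$-linear category. Let $K^\oplus(\mathcal C_q)$ be its direct-sum K-theory. It is a $K(k)$-module.

**Lemma 5.1.** *The category $\mathcal C_q$ is Krull–Schmidt. The $K(k)$-module $K^\oplus(\mathcal C_q)$ is a filtered colimit of finite sums of modules $K(D)$, where $D$ is a finite-dimensional division $k$-algebra.*

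*Proof.* Given an object $(W;g)$, expand all the $g_i^{\pm1}\in\operatorname{End}(W)\otimes A$ in a $k$-basis of $A$. Let $\Pi\subset\operatorname{End}(W)$ be the algebra generated by the coefficients. Then $g_i\in(\Pi\otimes A)^\times$, so each finite-dimensional $\Pi$-module defines an object of $\mathcal C_q$.

This functor is fully faithful: a map intertwining the $g_i$ also intertwines their inverses, and hence all the coefficients. Its image contains $(W;g)$. This proves the Krull–Schmidt property.

Iyama proved that every finitely generated module over an artin algebra is a summand of a finitely generated module $N$ for which $\operatorname{End}(N)$ is quasi-hereditary, and so has finite global dimension [Iy]. Thus $\mathcal C_q$ is the directed union of subcategories $\operatorname{add}(N)$ with this property.

The category $\operatorname{add}(N)$ is equivalent to that of finitely generated projective $\operatorname{End}(N)$-modules. By resolution and dévissage [Qu2], its K-theory is that of the semisimple algebra $\operatorname{End}(N)/\mathrm{rad}$. All the functors involved are $k$-linear. ∎

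**Lemma 5.2.** *We have $\pi_0|K^\oplus(\mathcal C_\bullet)|=\mathbb Z$. There is a natural $K(k)$-linear map*

$$|K^\oplus(\mathcal C_\bullet)|\longrightarrow K(A)\times K(k)$$

*that is bijective on $\pi_m$ for $m\ge1$. If $A$ is commutative, it is a map of $E_\infty$-rings.*

*Proof.* Let $\mathcal F_q$ be the category of strings of $q$ isomorphisms between finitely generated free $(A\times k)$-modules. All structure maps of $\mathcal F_\bullet$ are equivalences. Send $(W;g)$ to the string of automorphisms $(g_i,1)$ of $W\otimes(A\times k)$. This is a simplicial $k$-linear functor $\mathcal C_\bullet\to\mathcal F_\bullet$. If $A$ is commutative, it is symmetric monoidal for tensor products.

The groupoid of isomorphisms in $\mathcal C_q$ is the disjoint union of the action groupoids of $GL_r(k)$ on $GL_r(A)^q$. After realization in $q$, the map on groupoids becomes

$$\coprod_rB\big(GL_r(A)\rtimes GL_r(k)\big)\longrightarrow\coprod_rBGL_r(A\times k).$$

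It is induced by the isomorphisms $(g,\gamma)\mapsto(g\gamma,\gamma)$, so it is an equivalence. Group completion commutes with realization, and the lemma follows. ∎

**Proof of Theorem C.** Let $\widetilde K_q$ be the fibre of the split map $K^\oplus(\mathcal C_q)\to K(k)$ that forgets the $g_i$. By Lemma 5.2,

$$|\widetilde K_\bullet|\simeq\tau_{\ge1}K(A)$$

as $K(k)$-modules.

The $q$-simplices of $X_k(A)$ are the isomorphism classes in $\mathcal C_q$, modulo adding copies of the trivial object $(k;1,\dots,1)$. They form a commutative monoid whose group completion is $\pi_0\widetilde K_q$. There is only one vertex, so $X_k(A)\simeq\pi_0\widetilde K_\bullet$.

If $k$ is algebraically closed, every $D$ in Lemma 5.1 is $k$. Hence $\widetilde K_q\otimes_{K(k)}H\mathbb Z$ is discrete, with value $\pi_0\widetilde K_q$. Realizing proves part (1).

If $k$ is finite, every $D$ is a finite field of characteristic $p$. Its higher K-groups are finite of order prime to $p$ [Qu1]. Hence $(\widetilde K_q)_{(p)}$ is discrete. Realizing proves part (2).

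Finally, take $A=k=F$ algebraically closed. In the cofibre sequence

$$\tau_{\ge1}K(F)\otimes_{K(F)}H\mathbb Z\to H\mathbb Z\to H\mathbb Z\otimes_{K(F)}H\mathbb Z,$$

the second map is split injective. Rationalizing and applying (Q1) gives formula (1). ∎

**Proof of Theorem D.** Take $k=\mathbb F_p$ and $A$ commutative. As above, each $K^\oplus(\mathcal C_q)_{(p)}$ is discrete. So $|K^\oplus(\mathcal C_\bullet)|_{(p)}$ is the $E_\infty$-ring underlying the simplicial commutative ring

$$\mathcal S(A)=K_0^\oplus(\mathcal C_\bullet)\otimes\mathbb Z_{(p)}.$$

By Lemma 5.2, the natural ring map $\mathcal S(A)\to K(A)_{(p)}$ is, for $A\ne0$, the inclusion of the components indexed by $\mathbb Z_{(p)}\subset K_0(A)_{(p)}$. It is Zariski-locally surjective on components, because finitely generated projective modules are locally free.

Connective $p$-local K-theory is a Zariski sheaf of spaces on quasi-compact quasi-separated schemes [TT, §8]. It is therefore the sheafification of $\mathcal S$, extended from affine schemes by limits. Sheafification and limits are computed on underlying spaces, both for simplicial commutative rings and for connective $E_\infty$-rings. This gives the required structure.

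The homotopy ring of a simplicial commutative ring has divided powers in positive even degrees, by a theorem of Cartan; see [Ri]. Thus $y^p=p!\,\gamma_p(y)$ after localizing at $p$. Divisibility by $p$ is detected after that localization. ∎

## 6. Inassaridze's conjecture

Put $\Gamma=St(\mathbb Z)$. For a ring $A$ with unitalization $A^+$, the groups $St(A)$ and $K_3(A)$ are the kernels of the maps induced by $A^+\to\mathbb Z$. The group $\Gamma$ acts through the splitting $\mathbb Z\to A^+$.

If $A$ is unital, then $A^+\cong A\times\mathbb Z$ and these are the usual groups. The action is conjugation through $\Gamma\to St(A)$. It is inner, but not trivial as asserted in [In], and equivariant homology detects the difference.

Let $A$ be unital and $G=St(A)$. Consider the isotropy spectral sequence

$$E^1_{s,t}=H_t(\Gamma;\mathbb Z[G^s])\Longrightarrow H_{s+t}(G\rtimes\Gamma),\qquad E^2_{s,0}=H^\Gamma_s(G).$$

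The group $G\rtimes\Gamma\cong St(A)\times St(\mathbb Z)$ has $H_1=H_2=0$. Also $E^1_{0,1}=H_1(\Gamma)=0$. Therefore

$$H_1^\Gamma(G)=H_2^\Gamma(G)=0,\qquad d^2\colon H_3^\Gamma(G)\twoheadrightarrow E^2_{1,1}.\tag{5}$$

By Shapiro's lemma, $E^2_{1,1}$ is generated by symbols $\langle g,\gamma\rangle$, where $\gamma\in\Gamma$ fixes $g\in G$. The relations are invariance under $\Gamma$ and multiplicativity in each variable.

**Proof of Theorem E(1).** Take $A=\mathbb Z$. If $\gamma$ fixes $g$, their images $\bar g,\bar\gamma$ in some $SL_r(\mathbb Z)$ commute. Let $(\mu_i,\lambda_i)$ be their joint eigenvalues, and put

$$\phi\langle g,\gamma\rangle=\sum_i\mu_i\otimes\lambda_i=\sum_\lambda\det(\bar g\mid W_\lambda)\otimes\lambda\ \in\ \overline{\mathbb Q}{}^\times\otimes\overline{\mathbb Q}{}^\times.$$

Here the $W_\lambda$ are the generalized eigenspaces of $\bar\gamma$. This expression is independent of $r$ and invariant under conjugation. The second formula shows that it is multiplicative in $g$, and by symmetry it is multiplicative in $\gamma$. So $\phi$ is a homomorphism on $E^2_{1,1}$.

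Let $u\ne\pm1$ be a unit of norm 1 in a real quadratic field. Multiplication by $u$ on the ring of integers gives a matrix in $SL_2(\mathbb Z)$. For any lift $g\in St(\mathbb Z)$ of that matrix,

$$\phi\langle g,g\rangle=2\,u\otimes u.$$

Such units from distinct quadratic fields are multiplicatively independent, because they transform by distinct Galois characters. Hence $\phi$ has image of infinite rank. By (5), $H_3^\Gamma(St(\mathbb Z))$ has infinite rank. On the other hand, $K_3(\mathbb Z)=\mathbb Z/48$ [LS].

The ring $A=\mathbb Z\times t\mathbb Z[t]$ has $\mathbb Z$ as a retract, so $H_3^\Gamma(St(A))$ also has infinite rank. Since $A^+\cong\mathbb Z\times\mathbb Z[t]$, we have $K_3(A)=\mathbb Z/48$. ∎

**Proof of Theorem E(2).** We may assume $A\neq0$. Let $X^{GL}$, $X^E$ and $X^{St}$ be the quotients by $\Gamma$ of the nerves of $GL(A)$, $E(A)$ and $St(A)$. The group $\Gamma$ maps onto $SL(\mathbb F_p)$, which has the same orbits on finite tuples as $GL(\mathbb F_p)$. So $X^{GL}=X_{\mathbb F_p}(A)$. By Theorem C(2), it suffices to prove $H_3(X^{St})\cong\pi_3X^{GL}$.

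All three quotients are connected simplicial commutative monoids under block sum. To see this for $St(A)$, let an injection of the index set act by relabelling the generators. On any finite subset, this agrees with the action of an element of $\Gamma$, namely a lift of an even permutation matrix. Injections with disjoint images give commuting subgroups. Thus block sum is well defined, unital, associative and commutative on orbits.

Let $R^{GL}$, $R^E$ and $R^{St}$ be the degreewise group completions. They are weakly equivalent to the three quotients. The monoid $X^E_q$ is the kernel of the surjection $X_q^{GL}\to K_1(A)^q$. This gives an exact sequence

$$0\to R^E\to R^{GL}\to BK_1(A)\to0.$$

Likewise, $X^E_q$ is the quotient of $X_q^{St}$ by the image of the central subgroup $K_2(A)^q$. So $R^E$ is the cokernel of $BK_2(A)\to R^{St}$. By the Dold–Kan correspondence, the kernel of this map is $BJ$ for some subgroup $J\subset K_2(A)$. We obtain

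$$0\to B(K_2(A)/J)\to R^{St}\to R^E\to0.$$

The two sequences show that $\pi_3X^{St}\cong\pi_3X^{GL}$. By (5), the H-space $X^{St}$ is 2-connected. Hurewicz's theorem completes the proof. ∎

**Remark.** We have not used Theorem 23 or Corollary 24 of [In]. That theorem requires $St(A)\to E(A)$ to have a $\Gamma$-equivariant section, which fails for $A=\mathbb Z$. The commuting matrices $\operatorname{diag}(-1,-1,1)$ and $\operatorname{diag}(-1,1,-1)$ have lifts whose commutator is $\{-1,-1\}\neq1$.
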